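\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bdd}{\partial}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}

\begin{document}

\title[Genus $g+k$ Goeritz groups]{When the genus $g+k$ Goeritz group of a genus $g$ handlebody is finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Goeritz group of the genus $g+k$ Heegaard splitting of a genus $g$ handlebody is shown to be finitely generated if and only if $k\le 1$ or $g+k\le 3$. The case $g=0$ says that the genus $n$ Goeritz group of $S^3$ is not finitely generated for $n\ge 4$, so Powell's conjecture fails in these genera.
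\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a Heegaard surface in a $3$-manifold $M$. The {\em Goeritz group} $G(M,\Sigma)$ consists of the isotopy classes of diffeomorphisms of $(M,\Sigma)$ that preserve each side of $\Sigma$ and become isotopic to the identity once $\Sigma$ is forgotten. Splittings of $S^3$ and of handlebodies are determined by their genus \cite{Wa}, \cite{CG}. We may therefore write $G_{g,k}$ for the Goeritz group of the genus $g+k$ splitting of the genus $g$ handlebody. When $g=0$ we follow \cite{Sc2} and trade the ball for $S^3$.

Goeritz \cite{Go} found finitely many generators for $G_{0,2}$. Powell \cite{Po} proposed a finite generating set for every $G_{0,n}$, and a gap in his argument \cite{Sc1} left the proposal as a conjecture. It holds for $n=3$ by work of Freedman and Scharlemann \cite{FS}; see also \cite{CKL1}. Scharlemann \cite{Sc2} suggested approaching the conjecture by induction on the co-genus $k$, and took the first step by giving $4g+1$ generators for $G_{g,1}$. Iguchi \cite{Ig1} later showed that $G_{g,1}$, $g \geq 2$, is finitely presented. Here we determine exactly how far finite generation extends. Theorems \ref{thm:notfg} and \ref{thm:torus}, together with the cases just listed and the finite groups $G_{g,0}$ and $G_{0,1}$, give:

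\begin{thm}\label{thm:main}
The group $G_{g,k}$ is finitely generated if and only if $k\le 1$ or $g+k\le 3$.
\end{thm}

\begin{cor}\label{cor:powell}
For each $n\ge 4$ the genus $n$ Goeritz group of $S^3$ is not finitely generated. In particular Powell's conjecture is false in genus $n$.
\end{cor}

We also show that the complex of reducing spheres, which Zupan \cite{Zu} related to Powell's conjecture, is disconnected for all $n\ge4$ (Corollary \ref{cor:spheres}).

The reader should know that a recent preprint of Iguchi \cite{Ig2} asserts Powell's conjecture in all genera. That assertion and Corollary \ref{cor:powell} cannot both be true. We do not claim to have located the faulty step in \cite{Ig2}, and for that reason the proof of the corollary is given in full. The one ingredient it shares with \cite{Ig2}, the $2$-connectivity of the disk complex, is reproved in the Appendix. Our examples are compatible with Scharlemann's theorems that eyeglass twists and conjugates of Powell's elements generate \cite{Sc3}, and that the conjecture is stably true \cite{Sc4}. They occur in just the situation to which Cho, Koda and Lee \cite{CKL2} reduced the genus $4$ problem: two reducing spheres that miss a common non-separating disk.

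Here is the idea. The proof in \cite{Sc2} relies on carrying an unknotted tube bodily through a meridian disk. We use instead a tube along an unknotting tunnel of a knot $K$. A foot of this tube can still circle a meridian, but the tube is tied to the knot exterior. In Sections \ref{sect:knot} and \ref{sect:sign} this is turned into a $\zed_2$-valued invariant of curves. The invariant shows that the meridian $b_K$ of the tunnel locally separates the complex of weak reducing pairs. That complex has no first homology, so the separation is global, and a suitable eyeglass twist moves the base vertex across it. Finitely many elements of the Goeritz group can account for only finitely many knots (Section \ref{sect:goeritz}). The one new positive case, $G_{1,2}$, is treated in Section \ref{sect:torus}.

\section{Weak reducing pairs}\label{sect:weak}

Let $M=A\cup_\Sigma B$ be a genus $n$ Heegaard splitting. Curves are simple and closed, and two isotopy classes are called {\em disjoint} if they have disjoint representatives. An {\em $A$-meridian} is an essential curve in $\Sigma$ that bounds a disk in $A$, and similarly for $B$. A curve that is both is a {\em reducing curve}. The Dehn twist about $c$ is denoted $\tau_c$. We often use the fact that if a one-holed torus in $\Sigma$ contains a non-separating $A$-meridian, then its boundary is an $A$-meridian, being a band sum of two copies of the first. The same goes for $B$.

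\begin{lemma}\label{lemma:surgery}
Any two $A$-meridians disjoint from a curve $x$ are joined by a sequence of $A$-meridians disjoint from $x$, with consecutive terms disjoint. If the first term is non-separating, all terms but the last can be taken non-separating. The same holds for $B$.
\end{lemma}

\begin{proof}
Surger the first disk along an outermost subdisk of the last. The two resulting meridians miss $x$ and the first, and meet the last in fewer points. If the first is non-separating then, for homological reasons, so is one of the two. Now induct.
\end{proof}

The {\em disk complex} $\Gamma$ has a vertex for each isotopy class of $A$-meridian and one for each isotopy class of $B$-meridian, so a reducing curve appears twice. Pairwise disjoint vertices span a simplex. The subcomplexes $\calD_A$, $\calD_B$ spanned by the two kinds of vertices are contractible \cite{Mc}.

\begin{prop}\label{prop:conn}
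If $M=S^3$ and $n\ge3$, or if $M$ is a solid torus and $n=3$, then $\Gamma$ is $2$-connected.
\end{prop}

This is not new: see \cite{CT}, \cite{Ig2} for $S^3$ and \cite{Ba} for the solid torus. A proof is given in the Appendix.

Let $W\subset\calD_A\times\calD_B$ be the union of the cells $\sigma\times\sigma'$ for which $\sigma\cup\sigma'$ spans a simplex of $\Gamma$. Its vertices are the {\em weak reducing pairs} $(\alpha,\beta)$, and an edge replaces one coordinate by a disjoint curve. The complex $\Gamma$ is the double mapping cylinder of $\calD_A\leftarrow W\to\calD_B$, so it has the homotopy type of the suspension of $W$. Hence:

\begin{cor}\label{cor:W}
In the cases of Proposition \ref{prop:conn}, $W$ is connected and $H^1(W;\zed_2)=0$.
\end{cor}

Finally we recall the {\em eyeglass twists} of \cite{FS}. Take a weak reducing pair $(\alpha,\beta)$ and an arc $\kappa\subset\Sigma$ joining $\alpha$ to $\beta$, with interior disjoint from both. Let $\alpha'$ be the third boundary curve of a regular neighborhood of $\alpha\cup\kappa\cup\beta$, and put
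$$\eta=\tau_\alpha\tau_\beta\tau_{\alpha'}^{-1}.$$
In $A$ the curve $\alpha$ bounds a disk and $\beta\cup\alpha'$ bounds an annulus; twisting along these extends $\eta$ over $A$. Symmetrically, $\eta$ extends over $B$. The extension is supported in a ball, namely a neighborhood of $\kappa$ and the two disks, so $\eta\in G(M,\Sigma)$.

\section{A knotted meridian}\label{sect:knot}

Through Section \ref{sect:goeritz}, $S^3=A\cup_\Sigma B$ has genus $n\ge4$, and $r=n-2\ge2$. Let $\calG$ be the group of orientation-preserving mapping classes of $\Sigma$ that extend over both $A$ and $B$. Restriction to $\Sigma$ identifies $G_{0,n}$ with $\calG$.

Fix a reducing curve $c_0$ that divides the splitting into summands of genus $2$ and genus $r$. In the second summand fix standard $A$-meridians $a_1,\dots,a_r$ and $B$-meridians $b_1,\dots,b_r$. Thus $a_i$ meets $b_i$ once, and there are no other intersections.

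Let $K$ be a non-trivial knot with an unknotting tunnel, and let $E(K)$ be its exterior. By \cite{Wa} a neighborhood of the union of $K$ and the tunnel can be identified with the $B$ side of the genus $2$ summand. Let $b=b_K$ be the meridian of the tunnel and let $b_0$ be a meridian of $K$ disjoint from it, both missing $c_0$. Adding a $2$-handle to $A$ along $b$ produces $E(K)$ with $r$ $1$-handles attached, so
\begin{equation}\label{eq:group}
\pi_1(A)/\langle\!\langle b_K\rangle\!\rangle\cong\pi_1(E(K))*\zed^{*r}.
\end{equation}

Let $F$ be the closed genus $r+1$ surface obtained by compressing $\Sigma$ along $b$. Regard the two scars as points $z,w$, so that $\Sigma-b=F-\{z,w\}$. Cutting $B$ along the disk bounded by $b$ gives a handlebody $B'$ with boundary $F$, for which $b_0,\dots,b_r$ is a complete system of meridians. Let $C$ be the compression body obtained from $F\times I$ by attaching $2$-handles along $a_1,\dots,a_r$. Then $\bdd_+C=F$, $\bdd_-C$ is a torus $T$, and the arc $I_z=\{z\}\times I$ runs from one to the other. We have $\pi_1(C-I_z)\cong\pi_1(T-\{point\})*\zed^{*r}$, so
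\begin{equation}\label{eq:loop}
\text{a small loop in $F$ around $z$ is non-trivial in }\pi_1(C-I_z).
\end{equation}

\begin{defin}
A {\rm $z$-meridian} is a curve in $F-z$ that is essential in $F$ and bounds a disk in $C-I_z$. An essential curve in $F$ is {\rm weak} if it can be isotoped in $F$ to miss some meridian of $B'$.
\end{defin}

\begin{lemma}\label{lemma:zmer}
Every $A$-meridian disjoint from $b$ is a $z$-meridian. In particular it is essential in $F$.
\end{lemma}

\begin{proof}
Cut $A$ along disks $D_1,\dots,D_r$ bounded by $a_1,\dots,a_r$ to get a genus $2$ handlebody $A'$. We first check that $\bdd A'-b$ is incompressible in $A'$. A compressing disk $D$ would be properly embedded in $E(K)$, so $\bdd D$ would bound a disk in $\bdd E(K)$ containing one or both scars. If one, then $b$ bounds a disk in $A$ and $S^3$ contains a non-separating sphere. If both, then $D$ cuts $A'$ into two solid tori with $b$ on one of them. Then $\pi_1(E(K))$ is the free product of $\zed$ and a cyclic group, which forces $K$ to be trivial.

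By the loop theorem $\pi_1(\bdd A'-b)\to\pi_1(A')$ is injective. Taking free products with $\zed^{*r}$, the complex $(\Sigma-b)\cup D_1\cup\dots\cup D_r$ is $\pi_1$-injective in $A$. An $A$-meridian $c\subset\Sigma-b$ is therefore null-homotopic in this complex, and hence in $C-I_z$. By Dehn's lemma it bounds a disk there. By (\ref{eq:loop}), $c$ bounds no disk in $F$ that contains $z$, and by symmetry none that contains $w$. Since $c$ is essential in $\Sigma$, it is essential in $F$.
\end{proof}

The rest of this section produces an $A$-meridian that cuts all weak curves into short pieces. Twisting along a curve that blocks all waves is a familiar device; compare \cite{He}. Fix a hyperbolic metric on the closed surface $F$.

\begin{lemma}\label{lemma:angle}
There are an $A$-meridian $a$ disjoint from $b$ and a number $\theta>0$ with this property: when curves are made geodesic in $F$, every meridian of $B'$ crosses $a$ somewhere at an angle of at least $\theta$.
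\end{lemma}

\begin{proof}
Let $x_0,\dots,x_r$ be the basis of $\pi_1(B')$ dual to $b_0,\dots,b_r$. View $F$ as a connected sum of tori, one for each $b_i$. For each $i\ne1$ take a curve in the $i$th torus that crosses $b_i$ twice in the same direction, and band these curves to a parallel copy of $b_1$. With suitable bands and orientations the result is a curve $u\subset F-\{z,w\}$ that meets $a_1$ once and reads the word $U=x_0^2x_2^2\cdots x_r^2$. Let $a$ be the boundary of a thin neighborhood of $a_1\cup u$. It is an $A$-meridian, and it reads the cyclically reduced word $x_1Ux_1^{-1}U^{-1}$.

Now make all curves geodesic; $a$ still reads this word. Cut $F$ along the $b_i$ to get a planar surface $P$. Form the Whitehead graph, whose vertices $x_i^{\pm1}$ are the components of $\bdd P$ and whose edges are the arcs of $a\cap P$. Ignoring multiplicities, it consists of the path
$$x_0^{-1},\ x_0,\ x_2^{-1},\ x_2,\ \dots,\ x_r^{-1},\ x_r$$
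and of edges joining each of $x_1,x_1^{-1}$ to both ends of this path. So the graph is connected and has no cut vertex.

Each $b_i$ crosses $a$. Let $e$ be any other meridian of $B'$. Either $e$ lies in $P$ or, by an outermost arc argument, some arc of $e\cap P$ has both ends on one component $\bdd_0$ of $\bdd P$. Call this curve or arc $\omega$. It separates the components of $\bdd P$ that it does not touch into two non-empty sets. Hence $\omega$ crosses an edge $\sigma$ of the graph, and when $\omega$ is an arc we can choose $\sigma$ with no end on $\bdd_0$. A geodesic that crosses $\sigma$ at a small enough angle follows $\sigma$ and leaves $P$ through the same boundary components. Since $\omega$ does not do this, and there are only finitely many edges, the angle is bounded below independently of $e$.
\end{proof}

\begin{prop}\label{prop:short}
There are a homeomorphism $\phi$ of $\Sigma$ that is the identity near $b$ and extends over $A$, and a number $\ell$, such that every segment of length $\ell$ on a weak geodesic crosses the geodesic isotopic in $F$ to $d=\phi(a_1)$. (A segment may wrap around its geodesic.)
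\end{prop}

\begin{proof}
Consider the group generated by Dehn twists about the $A$-meridians that miss $b$. Its elements extend over $A$. These meridians include $a_i$ and the boundaries of all one-holed tori in $\Sigma-b$ containing $a_i$. The latter fill $F-a_i$, so an essential curve in $F$ disjoint from all these meridians would be isotopic to both $a_1$ and $a_2$. Thus the image of the group in the mapping class group of $F$ is infinite and preserves no multicurve. By Ivanov's theorem \cite{Iv} such a subgroup contains a pseudo-Anosov element. Applying a high power of it to $a_1$ gives a curve $d_0$ such that $a\cup d_0$ fills $F$.

Put $d_j=\tau_a^j(d_0)$. We claim that $d=d_j$ and $\ell=j$ will do for some $j$. If not, then for every $j$ there are a geodesic meridian $e_j$ of $B'$ and a segment of length $j$, on a simple closed geodesic, that crosses neither $e_j$ nor the geodesic $d_j$. Pass to a subsequence so that $d_j\to D_\infty$ and $e_j\to E_\infty$ in the Hausdorff topology on geodesic laminations, and so that the segments, based at their midpoints, converge to a complete geodesic. The closure of that geodesic contains a minimal lamination $\mu$, which crosses neither $D_\infty$ nor $E_\infty$.

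The lamination $D_\infty$ consists of $a$ and of leaves that follow the arcs of $d_0-a$ and spiral onto $a$. Since $a\cup d_0$ fills, its complementary regions are ideal polygons. The only minimal lamination that fails to cross $D_\infty$ is therefore $a$, and so $\mu=a$. But $E_\infty$ crosses $a$ at an angle of at least $\theta$, by Lemma \ref{lemma:angle}. This is a contradiction.
\end{proof}

Fix such a $d\subset\Sigma-b$. It is a $z$-meridian and is non-separating in $F$. Let $N\subset F$ be any annulus whose core is isotopic in $F$ to $d$, and let $S$ be the closure of $F-N$. An essential arc in $S$ with both ends on one component of $\bdd S$ can be closed up along that component in two ways. Call the results its {\em surgery curves}.

\begin{cor}\label{cor:finite}
There is a finite set $\calC$ of isotopy classes of essential curves in $F$, each disjoint from $d$ and not isotopic to $d$, with the following property. If a weak curve $c$ meets $N$ in spanning arcs, as few as possible under isotopy in $F$, then $c\cap N\neq\emptyset$, and all surgery curves of arcs of $c\cap S$ belong to $\calC$.
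\end{cor}

\begin{proof}
By Proposition \ref{prop:short} the geodesic $d$ cuts each weak geodesic into arcs of length at most $\ell$. These fall into finitely many isotopy classes of essential arcs in $F$ cut along $d$. Let $\calC$ be the set of their surgery curves. Minimal position is unique up to isotopy, so it remains only to see that no surgery curve is peripheral in $S$.

Let $\bdd_0,\bdd_1$ be the components of $\bdd S$, and suppose an arc of $c\cap S$ with both ends on $\bdd_0$ has a peripheral surgery curve. Being essential, the arc must then cut off an annulus containing $\bdd_1$. Every arc of $c\cap S$ with an end on $\bdd_1$ lies in this annulus and so has its other end on $\bdd_0$. Thus $c$ meets $\bdd_0$ at least twice more than it meets $\bdd_1$. This is impossible, since $c\cap N$ consists of spanning arcs.
\end{proof}

\section{Connection to the circle at infinity}\label{sect:sign}

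Let $\calZ$ be the set of weak $z$-meridians, taken up to isotopy in $F-z$. It contains $c_0$. The goal of this section is:

\begin{thm}\label{thm:sign}
There is a function $s:\calZ\to\zed_2$ such that
\begin{enumerate}
\item $s(c)=s(c')$ whenever $c,c'\in\calZ$ are disjoint in $F-z$;
\item for some eyeglass twist $\eta_K$ whose $B$-meridian is $b_K$, and for some $m$, the curve $\eta_K^m(c_0)$ lies in $\calZ$ and $s(\eta_K^m(c_0))\ne s(c_0)$.
\end{enumerate}
\end{thm}

From now on $N$ will be an annulus in $F-w$ that has $d$ as one boundary component and has a core curve $\delta$ passing through $z$. Each member of $\calC$ can be placed in $S$, uniquely up to isotopy in $S$, and it then becomes a curve in $F-z$. Which curve it becomes depends on $N$.

\begin{lemma}\label{lemma:neumann}
The annulus $N$ can be chosen so that no member of $\calC$, placed in $S$, is a $z$-meridian.
\end{lemma}

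\begin{proof}
Begin with any $N$. For $\gamma\in\pi=\pi_1(F-d,z)$ let $P_\gamma$ be a homeomorphism, supported away from $d\cup w$, that pushes $z$ around a loop and induces conjugation by $\gamma$ on $\pi$. It is isotopic to the identity of $F$. So if $N$ is replaced by $P_\gamma(N)$, a curve $y\subset S$ from $\calC$ is replaced by $P_\gamma(y)$. By a lemma of B.~H.~Neumann \cite{Ne}, no group is a finite union of cosets of subgroups of infinite index. It therefore suffices to show, for each $y$, that the set
$$X_y=\{\gamma\in\pi : P_\gamma(y)\text{ is a $z$-meridian}\}$$
is empty or lies in one such coset.

Cut $C$ along a disk in $C-I_z$ bounded by $d$, obtaining a compression body $C_d$. The natural map $\rho:\pi\to\pi_1(C_d,z)$ is onto, and the arc $I_z$ identifies $\pi_1(T)\cong\zed^2$ with a subgroup of $\pi_1(C_d,z)$. Let $F_y$ be the component of $F-(d\cup y)$ that contains $z$, and put $Q=\rho(\pi_1(F_y,z))$.

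Suppose $\gamma\in X_y$. By an innermost circle argument $P_\gamma(y)$ bounds a disk in $C_d-I_z$. Cut $C_d$ along this disk. The piece that contains $I_z$ also contains $T$. It is a compression body whose positive boundary is $P_\gamma(F_y)$ with its holes capped off. Its fundamental group is therefore $\rho(\gamma)Q\rho(\gamma)^{-1}$, and this is a free factor of $\pi_1(C_d,z)$ containing $\pi_1(T)$.

The factor is proper. Otherwise the disk would cut off a ball missing $I_z$. Then $P_\gamma(y)$, and so also $y$, would bound a disk in $\bdd_+C_d$ missing $z$. One of the two scars of $d$ is joined to $z$ inside $N$, which $y$ misses, so the disk bounded by $y$ could contain only the other scar. This would make $y$ trivial or parallel to $d$, contrary to Corollary \ref{cor:finite}.

Thus $Q$ is a non-trivial proper free factor, so it is malnormal and has infinite index. If $\gamma,\gamma'\in X_y$, the conjugates of $Q$ by $\rho(\gamma)$ and by $\rho(\gamma')$ both contain $\pi_1(T)\ne1$. Malnormality gives $\gamma^{-1}\gamma'\in\rho^{-1}(Q)$, as required.
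\end{proof}

Fix $N$ and its core $\delta\ni z$ as in Lemma \ref{lemma:neumann}.

\begin{lemma}\label{lemma:barrier}
No weak $z$-meridian $c$ meets $\delta$ transversally in the least number of points possible under isotopy in $F$.
\end{lemma}

\begin{proof}
Suppose $c$ does. After an isotopy fixing $\delta$ pointwise, $c$ meets $N$ in spanning arcs, one for each point of $c\cap\delta$. By Corollary \ref{cor:finite} there is at least one. Both $c$ and $d$ bound disks in $C-I_z$. Remove their circles of intersection and take an outermost subdisk of the first disk. This gives an arc $\omega\subset c$ that meets $d$ only in its ends and approaches $d$ from the same side at both. Moreover, for each of the two arcs $\lambda$ into which $\bdd\omega$ divides $d$, the curve $\omega\cup\lambda$ bounds a disk in $C-I_z$.

If $\omega$ leaves $d$ on the side away from $N$, then $\omega$ is an arc of $c\cap S$ and $\omega\cup\lambda$ is one of its surgery curves. Otherwise $\omega$ consists of an arc of $c\cap S$ and two spanning arcs of $N$. The spanning arcs cut $N$ into two rectangles, only one of which contains $z$. Choose $\lambda$ on the other rectangle and push it across. This isotopes $\omega\cup\lambda$, in $F-z$, to a surgery curve in $S$. In either case a member of $\calC$, placed in $S$, is a $z$-meridian. This contradicts the choice of $N$.
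\end{proof}

Next we record a curve in $F-z$ by a region in the universal cover of $F$, as Kent, Leininger and Schleimer do in \cite{KLS}. Fix a lift $\tilde z\in\widetilde F$ of $z$, and let $\tilde\delta$ be the lift of $\delta$ through $\tilde z$. The ends of $\tilde\delta$ divide the circle at infinity into two closed arcs $J_0,J_1$. Suppose $c\subset F-z$ is essential in $F$. Let $R(c)$ be the component of the complement of the preimage of $c$ that contains $\tilde z$, and let $\Lambda(c)$ be its limit set at infinity. The set $\Lambda(c)$ is infinite, and it depends only on the isotopy class of $c$ in $F-z$.

\begin{lemma}\label{lemma:side}
If $c\in\calZ$, then $\Lambda(c)$ is contained in exactly one of $J_0,J_1$.
\end{lemma}

\begin{proof}
Being infinite, it is not contained in both. Suppose it meets the interiors of both. The circle at infinity does not depend on the hyperbolic metric, so choose one in which $\delta$ is geodesic. We construct an ambient isotopy of $F$ in three stages, and lift it to $\widetilde F$.

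First carry $c$ to its geodesic representative $c^*$. This takes $R(c)$ to a convex region $R^*$ with limit set $\Lambda(c)$, and by assumption $R^*$ meets $\tilde\delta$. Second, keeping $c^*$ fixed, move the image of $\tilde z$ within $R^*$ to a point of $\tilde\delta$. Third, by an isotopy that preserves $\delta$, slide that point along $\tilde\delta$ back to $\tilde z$.

The resulting homeomorphism fixes $z$ and takes $c$ to a curve that meets $\delta$ in $|c^*\cap\delta|$ points. The track of $z$ lifts to a closed path, so it is null-homotopic. By the Birman exact sequence the homeomorphism is isotopic to the identity rel $z$. The image of $c$ is therefore still a weak $z$-meridian, and this contradicts Lemma \ref{lemma:barrier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
Define $s(c)=i$ when $\Lambda(c)\subset J_i$.

(1) Let $Y$ be the component of $F-(c\cup c')$ that contains $z$. It is not a disk. Nor is it an annulus: since $c$ and $c'$ are null-homotopic in $C-I_z$, that would contradict (\ref{eq:loop}). So $\pi_1(Y,z)$ is a non-abelian subgroup of $\pi_1(F,z)$. Its limit set is infinite and lies in $\Lambda(c)\cap\Lambda(c')$. Hence $s(c)=s(c')$.

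(2) The $A$-meridian $\phi(a_2)$ misses $b$ and $d$. Take an arc in $N$ from $z$ to $d$, and remove the intersections of $\phi(a_2)$ with it by sliding them along the arc and over $d$. Each slide is a band sum with a copy of $d$. After a further isotopy in $\Sigma-b$ we obtain an $A$-meridian $d'$ that misses $b$ and $N$. Its class in $H_1(F)$ is that of $\phi(a_2)$ plus a multiple of $[d]$, so $d'$ is not isotopic to $\delta$ in $F$.

Since $\delta$ is non-separating, for $i=0,1$ there is an arc $\kappa_i\subset F-w$ from $z$ to $d'$, with interior disjoint from $\delta\cup d'$, whose lift at $\tilde z$ leaves $\tilde\delta$ on the side of $J_i$. That lift ends on a lift $\tilde d_i$ of $d'$. The line $\tilde d_i$ misses $\tilde\delta$ and shares no end with it, so both of its ends lie in the interior of $J_i$.

Regard $\kappa_i$ as an arc in $\Sigma$ from $b$ to $d'$, and let $\eta_i$ be the eyeglass twist that it defines. The curve $\eta_i^m(c_0)$ is an $A$-meridian disjoint from $b$ and is isotopic to $c_0$ in $F$, so it lies in $\calZ$. On $(F,z)$ the twist $\eta_i$ pushes $z$ along $\kappa_i$, around $d'$, and back. Its lift fixing $\tilde z$ therefore acts at infinity as a deck transformation $\gamma_i$ that translates along $\tilde d_i$. It follows that $\Lambda(\eta_i^m(c_0))=\gamma_i^m\Lambda(c_0)$, and for large $m$ this set meets the interior of $J_i$. By Lemma \ref{lemma:side}, $s(\eta_i^m(c_0))=i$. Take $\eta_K=\eta_i$ with $i\ne s(c_0)$.
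\end{proof}

\section{Connection to the Goeritz group}\label{sect:goeritz}

For a non-separating $B$-meridian $b'$, let $\calS(b')$ consist of $b'$ and the boundaries of all one-holed tori containing $b'$. All of these are $B$-meridians. Such a boundary cuts a solid torus from $B$, so its one-holed torus contains no $B$-meridians except $b'$ and the boundary itself. Since $n\ge3$, it follows that a $B$-meridian belongs to $\calS(b')$ for at most one $b'$.

For $b=b_K$, the members of $\calS(b)$ are exactly the essential curves of $\Sigma$ that miss $b$ and are inessential in $F$. By Lemma \ref{lemma:zmer}, none of them is an $A$-meridian. Let $c_1=\eta_K^m(c_0)$ be the curve given by Theorem \ref{thm:sign}. Like $c_0$, it is a reducing curve that misses $b$.

\begin{thm}\label{thm:cut}
Every edge path in $W$ from $(c_0,c_0)$ to $(c_1,c_1)$ passes through a vertex $(\alpha,\beta)$ with $\beta\in\calS(b_K)$.
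\end{thm}

\begin{proof}
Call an edge of $W$ {\em special} if it has the form $\alpha\times[\beta,\beta']$ with $\beta\in\calS(b)$ and $\beta'\notin\calS(b)$.

For such an edge, $\alpha$ and $\beta'$ both miss $b$. This is clear if $\beta=b$. Otherwise $\beta$ bounds a one-holed torus containing $b$. The curve $\alpha$ lies outside this torus because $\beta$ is not an $A$-meridian, and $\beta'$ lies outside it because $\beta'\notin\calS(b)$. In either case $\beta'$ is essential in $F$, so it is a meridian of $B'$, and it misses $\alpha$. Together with Lemma \ref{lemma:zmer} this shows that $\alpha$ determines an element of $\calZ$.

Define a cellular $1$-cochain $\xi$ on $W$, with values in $\zed_2$, to be $s(\alpha)$ on the special edge $\alpha\times[\beta,\beta']$ and $0$ on all other edges. There are three kinds of $2$-cells.
\begin{itemize}
\item A triangle $[\alpha,\alpha',\alpha'']\times\beta$ has no special edge.
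\item A triangle $\alpha\times[\beta,\beta',\beta'']$ has no special edge or has two, each with value $s(\alpha)$.
\item A square $[\alpha,\alpha']\times[\beta,\beta']$ has no special edge or has two. Their values $s(\alpha)$ and $s(\alpha')$ agree by Theorem \ref{thm:sign}(1).
\end{itemize}
So $\xi$ is a cocycle. By Corollary \ref{cor:W} its sum along an edge path depends only on the ends of the path.

By Lemma \ref{lemma:surgery} there is an edge path
$$(c_0,c_0),\ (c_0,b),\ \dots,\ (c_1,b),\ (c_1,c_1)$$
in which all interior vertices have second coordinate $b$. Only its first and last edges are special, so the sum of $\xi$ along it is $s(c_0)+s(c_1)=1$. Every path with the same ends must therefore contain a special edge.
\end{proof}

\begin{cor}\label{cor:spheres}
For $n\ge4$ the complex of reducing curves of the genus $n$ splitting of $S^3$, in which disjoint curves are adjacent, is disconnected.
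\end{cor}

\begin{proof}
Disjoint reducing curves $c,c'$ give a path $(c,c),(c,c'),(c',c')$ in $W$, and no reducing curve lies in $\calS(b_K)$. So $c_0$ and $c_1$ lie in different components.
\end{proof}

\begin{thm}\label{thm:notfg}
If $k\ge2$ and $g+k\ge4$, then $G_{g,k}$ is not finitely generated.
\end{thm}

\begin{proof}
Put $n=g+k$, and let $K$ range over the $(2,2j+1)$ torus knots, $j\ge1$. These have tunnel number one. Their groups are pairwise non-isomorphic, freely indecomposable and non-cyclic, so the groups (\ref{eq:group}) are pairwise non-isomorphic. Hence the curves $b_K$ lie in distinct $\calG$-orbits. Note that the vertex $v_0=(c_0,c_0)$ of $W$ does not depend on $K$.

We claim that no finitely generated subgroup $G'\subset\calG$ contains all the $\eta_K$. Suppose one does. Since $W$ is connected, we can join $v_0$ by an edge path to its image under each of the generators. The second coordinates of the vertices on these paths form a finite set $E$, and only finitely many non-separating $B$-meridians $b'$ have $\calS(b')\cap E\ne\emptyset$. For each $K$, a concatenation of $G'$-translates of these paths and their reverses joins $v_0$ to $\eta_K^m(v_0)$. By Theorem \ref{thm:cut}, $\calS(b_K)$ meets a translate of $E$. So every $b_K$ lies in the orbit of one of the finitely many $b'$, a contradiction.

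This settles the case $g=0$. If $g\ge1$, thicken $A$ slightly, add the ball that contains the genus $2$ summand, and add $2$-handles along $b_1,\dots,b_{k-2}$. The result is a genus $g$ handlebody $H\subset S^3$ in which $\Sigma$ is a Heegaard surface. A diffeomorphism of $H$ that is isotopic to the identity extends over $S^3$, so restriction to $\Sigma$ defines a homomorphism $G(H,\Sigma)\to\calG$. Each $b_K$ bounds a disk in $B\cap H$, so each $\eta_K$ is an eyeglass twist of $(H,\Sigma)$ and lies in the image. By the claim the image is not finitely generated. Hence neither is $G(H,\Sigma)=G_{g,k}$.
\end{proof}

\section{The genus three splitting of a solid torus}\label{sect:torus}

Now let $V=A\cup_\Sigma B$ be the genus $3$ splitting of a solid torus, where $B$ is the compression body with $\bdd_-B=\bdd V$. Put $G=G(V,\Sigma)=G_{1,2}$, viewed as a group of mapping classes of $\Sigma$. Call an $A$-meridian {\em vertical} if it is the entire intersection of $\Sigma$ with a meridian disk of $V$. Such a curve is non-separating. Call a meridian {\em primitive} if some meridian of the other side meets it exactly once.

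Every sphere in $V$ separates, so every reducing curve separates $\Sigma$. Every essential separating curve bounds exactly one one-holed torus, which we call its {\em inside}. A separating $A$-meridian $\alpha$ has a unique non-separating $A$-meridian $\hat\alpha$ inside it; for non-separating $\alpha$ put $\hat\alpha=\alpha$. A separating $B$-meridian is {\em small} if it cuts a solid torus from $B$, and {\em large} if it cuts off a genus $2$ handlebody. A small meridian has non-separating $B$-meridians both inside and outside it. Disjoint large meridians are parallel.

\begin{lemma}\label{lemma:prim}
A non-separating $B$-meridian $b$ that misses two distinct non-separating $A$-meridians is primitive.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:surgery} we may take the two to be disjoint. They cut $A$ into one or two solid tori, and $b$ lies on the boundary of one of these. It is essential there, since it is not an $A$-meridian. Adding a $2$-handle along $b$ gives a submanifold of $V$ bounded by a sphere, hence a ball. So $b$ is a longitude of that solid torus.
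\end{proof}

\begin{lemma}\label{lemma:chain}
Suppose each of two non-separating $B$-meridians misses some $A$-meridian. Then they are joined by a sequence of non-separating $B$-meridians in which consecutive terms miss a common $A$-meridian.
\end{lemma}

\begin{proof}
Call two non-separating $B$-meridians equivalent if they are so joined. For an $A$-meridian $\alpha$, let $[\alpha]$ be the equivalence class of the non-separating $B$-meridians that miss $\alpha$, provided there are any. We first show that, for a fixed $B$-meridian $\beta$, all the defined classes $[\alpha]$ with $\alpha$ disjoint from $\beta$ coincide. This is clear if $\beta$ is non-separating.

If $\beta$ is a reducing curve, Lemma \ref{lemma:surgery} gives a non-separating $B$-meridian that misses both $\alpha$ and $\beta$. So $[\alpha]=[\beta]$.

Suppose $\beta$ is separating but not reducing. Then every $\alpha$ lies outside $\beta$. If $\beta$ is small, they all miss the $B$-meridian inside $\beta$. Suppose $\beta$ is large. Its outside is a one-holed surface of genus $2$. Two distinct, disjoint, non-separating $A$-meridians there would cut off a planar piece containing $\beta$, making $\beta$ an $A$-meridian. Hence disjoint choices of $\alpha$ have the same $\hat\alpha$, and by Lemma \ref{lemma:surgery} all choices do. It remains to see that $[\alpha]=[\hat\alpha]$ when $\alpha$ is separating and misses a non-separating $B$-meridian $b$. If $b$ is outside $\alpha$, it misses $\hat\alpha$. If $b$ is inside, then $\alpha$ is a small $B$-meridian, and $b$ can be replaced by one outside.

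Now use the connectedness of $W$. It gives a sequence of $B$-meridians joining the given two, in which consecutive terms are distinct, disjoint, and miss a common $\alpha$. One of any two consecutive terms is non-separating or small, so $[\alpha]$ is defined. The same class is thus attached to every term.
\end{proof}

\begin{lemma}\label{lemma:vertical}
In Lemma \ref{lemma:chain} the common $A$-meridians can be taken to be vertical.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:surgery} it is enough to consider distinct disjoint terms $b,b'$ that miss an $A$-meridian $\alpha$.

Suppose first that $b\cup b'$ separates $\Sigma$. Then it cuts from $B$ a solid torus that meets $\Sigma$ in a two-holed torus $Y$. Choose a one-holed torus $Y'\subset Y$. If $\alpha\subset Y$, choose $Y'$ to contain $\alpha$ or be bounded by it, and replace $\alpha$ by $\bdd Y'$. The solid torus has a meridian $b''\subset Y'$. It misses $\alpha$, and neither $b\cup b''$ nor $b''\cup b'$ separates. Insert $b''$ between $b$ and $b'$.

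So assume that $b\cup b'$ does not separate, and hence cuts $B$ into $\bdd V\times I$. If $\alpha$ is essential in the boundary of this product, it is vertical. If not, $\alpha$ is a reducing curve. It then splits off a summand that is a splitting of $V$ of genus $1$ or $2$, containing respectively neither or one of $b,b'$. This summand is standard and has at most one non-separating $B$-meridian, up to isotopy. So it contains a vertical curve that misses $b$ and $b'$.
\end{proof}

\begin{thm}\label{thm:torus}
Let $a$ be a vertical $A$-meridian and $b$ a primitive $B$-meridian disjoint from it. Then $G_{1,2}$ is generated by the stabilizers of $a$ and of $b$, and each of these is finitely generated.
\end{thm}

\begin{proof}
Consider the bipartite graph whose edges are all such pairs $(a,b)$. A spanning annulus in a compression body misses some complete system of disks, so every vertical curve misses a non-separating $B$-meridian. By Lemma \ref{lemma:vertical}, any two vertical curves are then joined by a sequence of vertical curves in which consecutive terms are distinct and miss a common non-separating $B$-meridian. That meridian is primitive by Lemma \ref{lemma:prim}. So the graph is connected.

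Next we show that $G$ is transitive on edges. Given $(a,b)$, put $b_1=b$. An outermost arc argument gives an $A$-meridian $a_1$ that meets $b_1$ once and misses $a$. Cut $B$ along $b_1$. The result has a non-separating meridian $b_2$ missing $a$, and we slide $b_2$ off the arc that remains of $a_1$. Now cut $A$ along $a\cup a_1$. As in Lemma \ref{lemma:prim}, the resulting solid torus has a meridian $a_2$ that meets $b_2$ once, and we slide $a_2$ off the arc that remains of $b_1$. The only intersections among $a,a_1,b_1,a_2,b_2$ are the points $a_i\cap b_i$. Any two such systems are related by an orientation-preserving homeomorphism of $\Sigma$, which extends over $A$ and $B$.

The orientation-preserving mapping class group of $V$ is generated by the meridional twist and the involution that reverses the core. Both are realized by maps preserving the system: the first by $\tau_a$, the second by a half twist on a one-holed torus that contains $a$ and misses the other four curves. So the homeomorphism can be chosen in $G$. Thus $G$ acts on a connected bipartite graph, preserving the two types of vertices, with one orbit of edges. It is therefore generated by the stabilizers of $a$ and $b$.

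To describe these stabilizers, let $x$ be a primitive meridian for the genus $3$ splitting of $M=S^3$, or a primitive $B$-meridian for that of $M=V$. Compressing along $x$ gives a genus $2$ Heegaard surface $\Sigma_x$ of $M$. It bounds a genus $2$ handlebody $H_x$ in which $\Sigma$ is a Heegaard surface. There is an exact sequence
$$G(H_x,\Sigma)\to \operatorname{Stab}_{G(M,\Sigma)}(x)\to G(M,\Sigma_x)\to1.$$
Indeed, a map that is trivial on $\Sigma_x$ is trivial on both its sides. For surjectivity, $\Sigma$ is unique up to isotopy in $H_x$, and $x$ is the only non-separating meridian of the compression body between $\Sigma$ and $\Sigma_x$. The left term is $G_{2,1}$, and the right term is $G_{0,2}$ or $G_{1,1}$. All three are finitely generated \cite{Go}, \cite{Sc1}, \cite{Sc2}, so the stabilizer is too. Taking $M=V$ settles the case of $b$.

For $a$, embed $V$ in $S^3$ with complement a solid torus $V'$, and put $B^*=B\cup V'$. Then $G\subset G(S^3,\Sigma)$, and $a$ is primitive in $S^3$. It suffices to show that every $\psi\in G(S^3,\Sigma)$ that preserves the oriented curve $a$ lies in $G$, for then the stabilizer of $a$ in $G$ has index at most $2$ in a finitely generated group. The union of $\Sigma-a$ and the disks bounded by $b_1,b_2$ includes into $B^*$ by an isomorphism on $\pi_1$. So the $B^*$-meridians $\psi(b_1),\psi(b_2)$, which miss $a$, are $B$-meridians, and $\psi$ extends over $V$. On $\bdd V$ the extension preserves the oriented meridian. It also preserves the longitude, which generates the kernel of $\pi_1(\bdd V)\to\pi_1(B^*)$. Hence it is isotopic to the identity of $V$, and $\psi\in G$.
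\end{proof}

\appendix
\section{Shrinking disks until they are level}

We prove Proposition \ref{prop:conn}. The method, a family of surfaces with thin necks, is Bachman's \cite{Ba}; it is applied to $S^3$ in \cite{Ig2}.

Let $M=S^3$, and let $\psi:S^j\to\Gamma$, $j\le2$, be simplicial. Write $\psi(x)=\sum_v x_v v$ in barycentric coordinates. Only finitely many vertices $v$ occur, and for each $x$ some $x_v\ge1/3$. We show that $\psi$ extends over $B^{j+1}$.

\medskip
\noindent{\bf Stage 1: A family of height functions.}
Represent each $v$ by a disk $D_v$, so that distinct adjacent vertices have disjoint disks. For example, take geodesic boundaries, pushed off slightly in the case of $B$-meridians, and span them by least area disks for metrics on $A$ and $B$ with convex boundary. Such disks are embedded, and are disjoint when their boundaries are \cite{MY}.

Delete a point off $\Sigma$ and the disks, so that everything lies in $\mathbb{R}^3$ with its height function $h$. After an ambient isotopy, each $D_v$ is horizontal near one of its interior points. Choose an ambient isotopy $\Theta_v^t$, $0\le t\le1$, that shrinks $D_v$ within itself into this horizontal part. Take its support so close to $D_v$ that distinct adjacent vertices have disjoint supports.

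Choose smooth functions $t_v:B^{j+1}\to[0,1]$ that equal $1$ on the set $\{x\in S^j:x_v\ge1/4\}$ and are supported in $\{\lambda x: 0<\lambda\le1,\ x\in S^j,\ x_v>0\}$. For each $y\in B^{j+1}$ the vertices with $t_v(y)>0$ are pairwise adjacent, so the maps $\Theta_v^{t_v(y)}$ have disjoint supports. Let $\Phi_y$ be their product, and put $f_y=h\circ\Phi_y|\Sigma$.

A {\em level circle} of a function on $\Sigma$ is a component of a level set that contains no critical point. Up to isotopy, a level circle persists under $C^1$-small changes of the function. By construction,
\begin{equation}\label{eq:level}
\begin{gathered}
\text{if $x\in S^j$ and $x_v\ge1/4$, then}\\
\text{$\bdd D_v$ is isotopic to a level circle of $f_x$.}
\end{gathered}
\end{equation}

Now perturb the family $f_y$ to be generic. If the perturbation is small, (\ref{eq:level}) still holds, and each $f_y$ is still the height function of an embedding isotopic to the inclusion of $\Sigma$. There are at most three parameters. So, by multijet transversality, each $f_y$ has finitely many critical points, all of type $A_1,\dots,A_4$ or $D_4$. Moreover the Milnor numbers $\mu_i$ of the critical points on any one level sum to at most $4$, since such a coincidence has codimension $\sum\mu_i-1$.

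\medskip
\noindent{\bf Stage 2: Each $f_y$ has a level circle that is a meridian.}
Cut $\Sigma$ along one regular level between each pair of consecutive critical values. If all these circles were inessential, some piece $Y$ would have genus $n$ and non-empty boundary, so $\chi(Y)\le1-2n\le-5$. But $\chi(Y)$ is the sum of the indices of the gradient at the critical points in $Y$. These all lie on one level, and each index is at least $-\mu_i$. So $\chi(Y)\ge-4$, a contradiction.

Hence some horizontal plane meets the embedded surface transversally and contains an essential circle. Take one that is innermost in the plane among the essential circles. The interior of the disk it bounds meets the surface only in inessential circles, and these can be removed by cutting and pasting. So it is a meridian.

\medskip
\noindent{\bf Stage 3: The extension.}
Let $\sigma(y)$ be the set of vertices of $\Gamma$ represented by level circles of $f_y$. It is non-empty by Stage 2, and it spans a simplex because distinct level circles are disjoint. The sets $\{y:v\in\sigma(y)\}$ form an open cover of $B^{j+1}$. A partition of unity subordinate to a finite subcover defines a map $\Psi:B^{j+1}\to\Gamma$ with $\Psi(y)$ in the simplex spanned by $\sigma(y)$.

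For $x\in S^j$ let $\psi'(x)$ have barycentric coordinates proportional to $\max(x_v-1/4,0)$. This point shares a simplex with $\psi(x)$ and, by (\ref{eq:level}), also with $\Psi(x)$. Linear homotopies give $\psi\simeq\psi'\simeq\Psi|S^j$, so $\psi$ is null-homotopic.

\medskip
When $M$ is a solid torus $V$, replace $h$ by the fibration $V\to S^1$ whose fibers are meridian disks. Stages 1 and 3 go through as before, and no genericity is needed. In Stage 2, any fiber transverse to the surface meets it in an essential circle, since otherwise cutting and pasting would compress $\bdd V=\bdd_-B$ in $B$. An innermost such circle is again a meridian. \qed

\begin{thebibliography}{CKL2}

\bibitem[Ba]{Ba} D. Bachman, {\em Topological index theory for surfaces in 3-manifolds}, Geom. Topol. {\bf 14} (2010), 585--609.

\bibitem[CT]{CT} M. Campisi and L. Torres, {\em The disk complex and topologically minimal surfaces in the 3-sphere}, arXiv:1912.03329.

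\bibitem[CG]{CG} A. Casson and C. McA. Gordon, {\em Reducing Heegaard splittings}, Topology Appl. {\bf 27} (1987), 275--283.

\bibitem[CKL1]{CKL1} S. Cho, Y. Koda and J. H. Lee, {\em The Powell Conjecture for the genus-three Heegaard splitting of the 3-sphere}, arXiv:2402.07438.

\bibitem[CKL2]{CKL2} S. Cho, Y. Koda and J. H. Lee, {\em A note on reducing spheres for the genus-4 Heegaard surface in the 3-sphere}, arXiv:2604.15722.

\bibitem[FS]{FS} M. Freedman and M. Scharlemann, {\em Powell moves and the Goeritz group}, arXiv:1804.05909.

\bibitem[Go]{Go} L. Goeritz, {\em Die Abbildungen der Brezelfl\"ache und der Vollbrezel vom Geschlecht 2}, Abh. Math. Sem. Univ. Hamburg {\bf 9} (1933), 244--259.

\bibitem[He]{He} J. Hempel, {\em 3-manifolds as viewed from the curve complex}, Topology {\bf 40} (2001), 631--657.

\bibitem[Ig1]{Ig1} D. Iguchi, {\em Finite presentations of the mapping class groups of once-stabilized Heegaard splittings}, arXiv:2203.14059.

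\bibitem[Ig2]{Ig2} D. Iguchi, {\em A proof of Powell's conjecture on the Goeritz group of $S^3$}, arXiv:2605.21905.

\bibitem[Iv]{Iv} N. V. Ivanov, {\em Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. {\bf 115}, Amer. Math. Soc., 1992.

\bibitem[KLS]{KLS} R. P. Kent IV, C. J. Leininger and S. Schleimer, {\em Trees and mapping class groups}, J. Reine Angew. Math. {\bf 637} (2009), 1--21.

\bibitem[Mc]{Mc} D. McCullough, {\em Virtually geometrically finite mapping class groups of 3-manifolds}, J. Differential Geom. {\bf 33} (1991), 1--65.

\bibitem[MY]{MY} W. H. Meeks III and S.-T. Yau, {\em The classical Plateau problem and the topology of three-dimensional manifolds}, Topology {\bf 21} (1982), 409--442.

\bibitem[Ne]{Ne} B. H. Neumann, {\em Groups covered by permutable subsets}, J. London Math. Soc. {\bf 29} (1954), 236--248.

\bibitem[Po]{Po} J. Powell, {\em Homeomorphisms of $S^3$ leaving a Heegaard surface invariant}, Trans. Amer. Math. Soc. {\bf 257} (1980), 193--216.

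\bibitem[Sc1]{Sc1} M. Scharlemann, {\em Automorphisms of the 3-sphere that preserve a genus two Heegaard splitting}, Bol. Soc. Mat. Mexicana {\bf 10} (2004), 503--514.

\bibitem[Sc2]{Sc2} M. Scharlemann, {\em Generating the genus $g+1$ Goeritz group of a genus $g$ handlebody}, arXiv:1108.4671.

\bibitem[Sc3]{Sc3} M. Scharlemann, {\em Generating the Goeritz group of $S^3$}, arXiv:2011.10613.

\bibitem[Sc4]{Sc4} M. Scharlemann, {\em Powell's conjecture on the Goeritz group of $S^3$ is stably true}, Algebr. Geom. Topol. {\bf 25} (2025), 3775--3787.

\bibitem[Wa]{Wa} F. Waldhausen, {\em Heegaard-Zerlegungen der 3-Sph\"are}, Topology {\bf 7} (1968), 195--203.

\bibitem[Zu]{Zu} A. Zupan, {\em The Powell conjecture and reducing sphere complexes}, J. London Math. Soc. {\bf 101} (2020), 328--348.

\end{thebibliography}

\end{document}
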